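\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\title{Testing Linear-Invariant Codes in Any Number of Vector Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For functions of one vector in $\F_q^n$, the effect of linear invariance on testability is well understood. Kaufman and Sudan treated linear codes. Bhattacharyya, Grigorescu and Shapira conjectured that every subspace-hereditary property is testable, and Tidor and Zhao proved this over prime fields. Tables of planes, cocycles and sums such as $a(x)+b(y)+c(x+y)$ are functions of several vectors, and lie outside that theory. We develop the theory for linear codes of functions of $k$ vectors, for every fixed $k$ and $q$:
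\begin{enumerate}
\item Every subspace-hereditary linear code is testable with one-sided error and $O(1/\eps)$ queries.
\item A $\mathrm{GL}_n$-invariant linear code over a finite field is locally testable {\bf if and only if} it is defined by local constraints.
\item For large $n$, the dimension of a subspace-hereditary linear code is a polynomial in $n$ and $q^n$. Its degree in $q^n$ determines the minimum distance up to a constant factor.
\end{enumerate}
The first two results follow from a stronger one: every finitely generated free resolution of a functor on finite vector spaces and injections is a coboundary expander in each degree.
\end{abstract}

\section{Introduction}\label{sec:intro}

Which symmetries force a locally defined property to be locally testable? The best understood case is that of functions on a finite vector space, with the linear maps as symmetries. In this paper we let the function have several vector arguments and require invariance only when the \emph{same} linear map is applied to all of them. We show that for linear codes this much weaker symmetry already implies testability, with the best possible dependence on the distance. We then describe the size and the structure of all such codes.

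\subsection{Background on property testing}

The distance between two functions on a finite set is the fraction of points where they differ, and $\dist(f,\calp)$ is the distance from $f$ to the nearest function with property $\calp$. A \emph{tester} for $\calp$ gets $\eps>0$ and oracle access to $f$. With probability at least $2/3$ it must accept if $f\in\calp$ and reject if $\dist(f,\calp)\ge\eps$. It has \emph{one-sided error} if it never rejects a member of $\calp$. The property is \emph{testable} if the number of queries can be bounded in terms of $\eps$ alone.

The classical algebraic tests, for linearity \cite{BLR} and for low degree \cite{AKKLR}, have a stronger feature. They make a fixed number of queries, always accept members of $\calp$, and reject any $f$ with probability at least $c\cdot\dist(f,\calp)$. We call such a procedure a \emph{local test with soundness $c$}. Repeating it gives a one-sided tester with $O(1/\eps)$ queries.

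\subsection{Invariance and the number of variables}

Kaufman and Sudan \cite{KS} explained these tests by symmetry. They showed that a linear code of functions on $\F_q^n$ is locally testable if it is invariant under linear maps and is defined by local constraints. Sudan \cite{Sudan} asked for a characterization of the testable linear-invariant properties. Bhattacharyya, Grigorescu and Shapira \cite{BGS} proposed one. They conjectured that every linear-invariant property that is closed under restriction to subspaces is testable, and proved this over $\F_2$ for constraints of complexity one. After \cite{BFHHL,FTZ}, Tidor and Zhao \cite{TZ} proved the conjecture over all prime fields.

The conjecture was modelled on the theorem that hereditary graph properties are testable \cite{AS}. That theorem holds in every arity, that is, for hypergraphs \cite{RS,AT}. The algebraic results above all concern arity one. One can of course view $(\F_q^n)^k$ as a single space $\F_q^{nk}$, but the results then require invariance under $\mathrm{GL}_{nk}$. Natural properties of functions of $k$ vectors are invariant only under the diagonal copy of $\mathrm{GL}_n$. Among the problems raised in \cite{BGS} is to extend their framework to more general invariances.

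In higher arity, particular codes have been analyzed one at a time. Examples are tables of planes \cite{RaSa}, direct sums \cite{DG}, and the coboundaries of spherical buildings \cite{Gromov,LMM}; see \cite{KL} for the relation between coboundary expansion and testing. Austin \cite{Austin} proved a qualitative stability theorem for a family of partial difference equations, on arbitrary compact abelian groups. First and Kaufman \cite{FK} gave a general criterion for testability, in which the expansion of certain local structures is a hypothesis. We know of no earlier theorem that derives testability from invariance alone for any $k\ge2$.

\subsection{The main result}

Fix a finite field $\F=\F_q$, an arbitrary field $\K$, and integers $k,r\ge1$. The characteristics of $\F$ and $\K$ may be equal. A \emph{space} is a finite-dimensional vector space over $\F$, and an \emph{injection} is an injective linear map.

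\begin{definition}[Subspace-Hereditary Code]\label{def:code}
A \emph{subspace-hereditary code of arity $k$} assigns to every space $V$ a $\K$-linear space $\calp(V)$ of functions $f:V^k\to\K^r$, subject to one condition. If $f\in\calp(V)$ and $\varphi:W\to V$ is an injection, then the function
\[
(x_1,\dots,x_k)\mapsto f(\varphi x_1,\dots,\varphi x_k)
\]
belongs to $\calp(W)$.
\end{definition}

We write $f|_W$ for the restriction of $f$ to $W^k$. The definition does not mention constraints. Nor does it imply that distinct codewords are far apart, which is what makes self-correction by majority possible for Reed--Muller codes.

Our bounds hold for a weight that gives degenerate tuples their due. Put
\[
\wt(f)=\sum_{x\in V^k:\ f(x)\ne0}|V|^{-\dim\operatorname{span}(x)},
\qquad
\dist^*(f,\calp)=\min_{g\in\calp(V)}\wt(f-g).
\]
Every term is at least $|V|^{-k}$, so $\dist^*\ge\dist$.

\begin{theorem}[Main Result]\label{thm:main}
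For every subspace-hereditary code $\calp$ there are an integer $m$ and a constant $c>0$ such that the following holds. If $\dim V\ge m$, $f:V^k\to\K^r$, and $W$ is a uniformly random $m$-dimensional subspace of $V$, then
\[
\Pr\bigl[\,f|_W\notin\calp(W)\,\bigr]\ \ge\ c\cdot\dist^*(f,\calp).
\]
In particular, $\calp$ is testable with one-sided error and $O(1/\eps)$ queries.
\end{theorem}

This is the conjecture of \cite{BGS} in every arity, for properties that are linear codes. To apply it one only has to check Definition \ref{def:code}. That is immediate for each of the following properties.

\begin{itemize}
\item Being of the form $\sum_i g_i(B_ix)$, where $B_1,\dots,B_t$ are fixed matrices over $\F$ with $k$ columns and the $g_i$ are arbitrary functions. One may also require each $g_i$ to lie in a given subspace-hereditary code.
\item Satisfying any family, finite or infinite, of identities $\sum_i c_if(B_iy)=0$ for all $y\in V^d$. Here the $B_i$ are $k\times d$ matrices, and $d$ may depend on the identity. This covers partial difference equations, degree bounds in separate variables, and the cocycle conditions for the group $V$.
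\item Being a table that lists, for every $k$-dimensional subspace, the restriction of one global function from a given subspace-hereditary code. Index the table by independent $k$-tuples and put zero at the other tuples.
\end{itemize}

We note two limitations. Theorem \ref{thm:main} does not cover non-linear properties, so it does not contain the theorem of Tidor and Zhao. Also, $m$ and $c$ depend on the code, and we obtain no explicit bounds on them.

\subsection{The characterization of testable invariant codes}

The next theorem concerns a single space $V$, and no hereditary family is given. A linear code $C$ of functions $V^k\to\K^r$ is \emph{invariant} if it is preserved by the diagonal action of $\mathrm{GL}(V)$. It is \emph{$t$-locally characterized} if it is the solution set of linear equations, each involving the values at no more than $t$ tuples.

\begin{theorem}\label{thm:charac}
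Let $\K$ be finite. For every $t$ there is $c=c(\F,\K,k,r,t)>0$ such that the following holds for every space $V$ and every invariant linear code $C$ of functions $V^k\to\K^r$.
\begin{enumerate}
\item If $C$ is $t$-locally characterized, then it has a local test with $q^{k^2t}$ queries and soundness $c$.
\item If $C$ has a local test with $t$ queries and positive soundness, then it is $t$-locally characterized.
\end{enumerate}
\end{theorem}

The second item is standard. Together they answer Sudan's question for linear codes with this symmetry.

In arity one the typical codes are spaces of low-degree polynomials. In higher arity they can be far larger, and a single integer measures by how much. Define the \emph{level} of $\calp$ to be the largest $\ell$ with the following property. For arbitrarily large $V$, some nonzero $f\in\calp(V)$ is supported on the tuples whose span contains a fixed $\ell$-dimensional subspace.

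\begin{theorem}\label{thm:structure}
Let $\calp$ be a subspace-hereditary code that is nonzero in arbitrarily large dimensions, and let $\ell\in\{0,\dots,k\}$ be its level. There is a polynomial $Q$ in two variables, of degree $\ell$ in the second, such that for all large $n$,
\[
\dim_\K\calp(\F^n)=Q(n,q^n)
\qquad\text{and}\qquad
\min_{0\ne f\in\calp(\F^n)}\wt(f)=\Theta(q^{-\ell n}).
\]
\end{theorem}

Reed--Muller codes have level $0$, the code of all functions has level $k$, and the code of the sums $a(x)+b(y)+c(x+y)$ has level $1$. The proof shows that, up to codes of lower level, $\calp$ is a direct sum of codes of polynomial dimension, one for each $\ell$-dimensional subspace. When the characteristics of $\F$ and $\K$ differ, the dimension formula is due to Nagpal \cite{Nagpal}, and $Q$ then depends only on $q^n$. As far as we know it is new in equal characteristic.

\subsection{Paper overview}

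We regard the constraints of a code, the relations among the constraints, and so on, as a chain complex that depends functorially on $V$. A Noetherianity theorem of Putman and Sam and of Sam and Snowden \cite{PS,SS} makes each term finitely generated. The \emph{link} of a subspace $A$ is the part of the complex that lives on the tuples whose span contains $A$. In Section \ref{sec:links} we prove the key algebraic fact: in large dimension, passing to a link preserves exactness. The link of a nonzero subspace therefore resolves a code of smaller arity, and we can argue by induction.

The induction is carried out in Section \ref{sec:testing}. Its base is a random cone argument in the style of Gromov \cite{Gromov}. Its step repairs violations inside one link at a time, following the method of Kaufman, Kazhdan and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK}. Each step moves one degree up in the complex, so we have to treat all degrees together. Section \ref{sec:charac} proves Theorems \ref{thm:charac} and \ref{thm:structure}, and Section \ref{sec:conclusion} lists some open problems.

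\section{Modules and Their Links}\label{sec:links}

A \emph{module} $M$ assigns a $\K$-vector space $M(V)$ to every space $V$ and a linear map $\varphi_*:M(V)\to M(V')$ to every injection $\varphi:V\to V'$, compatibly with composition. In the literature these are called VI-modules. Submodules, quotients, kernels and exactness are defined separately at each $V$. For $S\le V$ we write $\im M(S)$ for the image of $M(S)$ in $M(V)$.

Let $R_d(V)$ have as a basis the injections $\F^d\to V$. A homomorphism $R_d\to M$ is specified by an arbitrary element of $M(\F^d)$, the image of the identity. Hence homomorphisms from $R_d$ lift through surjections. A module is \emph{free} if it is a finite direct sum of modules $R_d$, and \emph{finitely generated} if it is a quotient of a free module. It is \emph{generated in degree at most $k$} if only summands with $d\le k$ are needed. For $k<0$ this means that the module is zero.

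We use one outside result, which holds for every finite field $\F$ and every field $\K$.

\begin{theorem}[\cite{PS,SS}]\label{thm:noeth}
Every submodule of a finitely generated module is finitely generated.
\end{theorem}

Call $M$ \emph{negligible} if $M(V)=0$ whenever $\dim V$ is large enough. Call $x\in M(V)$ \emph{torsion} if $\varphi_*x=0$ for some injection $\varphi$. Any two injections of $V$ into the same space differ by an automorphism of that space. So a torsion element is killed by every injection into every sufficiently large space. It follows that the torsion elements form a submodule, and that a finitely generated module consisting of torsion elements is negligible.

\begin{definition}[Link]
For a module $M$ and spaces $A\le V$, let
\[
M_A(V)=M(V)\Big/\sum_{S\le V,\ S\not\supseteq A}\im M(S).
\]
The \emph{link} of $M$ at a space $A$ is the module $(\lk_AM)(U)=M_A(A\oplus U)$.
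\end{definition}

Up to isomorphism the link depends only on $\dim A$, and $\lk_0M=M$. Since $M_A(V)$ is the cokernel of the natural map $\bigoplus_{S\not\supseteq A}M(S)\to M(V)$, the operation $\lk_A$ is right exact. It takes negligible modules to negligible modules.

\begin{lemma}\label{lem:free}
Let $\dim A=j$. Then $\lk_AR_d$ is a finite direct sum of copies of $R_{d-j}$, and is zero if $j>d$. Consequently, if $M$ is finitely generated in degree at most $k$, then $\lk_AM$ is finitely generated in degree at most $k-j$.
\end{lemma}

\begin{proof}
A basis of $(\lk_AR_d)(U)$ is given by the injections $(\alpha,\beta):\F^d\to A\oplus U$ whose image contains $A$. These are exactly the pairs of linear maps for which $B=\ker\beta$ has dimension $j$ and $\alpha|_B$ is an isomorphism onto $A$. There are finitely many choices of $(B,\alpha)$, and for each of them $\beta$ ranges over the injections $\F^d/B\to U$. The last assertion follows from right exactness.
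\end{proof}

Links do not preserve injectivity in general. We show that they do so in large dimension. Let $w=(\lambda_1,\dots,\lambda_t)$ be a list of linear functionals on a space $E$. For $T\subseteq[t]$ define an injection $\varphi_T:E\to E\oplus\F^t$ by
\[
\varphi_T(y)=\Bigl(y,\ \sum_{i\in T}\lambda_i(y)e_i\Bigr),
\]
and put
\begin{equation}\label{eq:D}
D_w=\sum_{T\subseteq[t]}(-1)^{|T|}(\varphi_T)_*\ :\ M(E)\to M(E\oplus\F^t).
\end{equation}
This is an iterated difference in new directions. We use it as repeated Cauchy--Schwarz is used in additive combinatorics, to eliminate unwanted terms one at a time. Related operators appear in Powell's work on generic representations \cite{Powell}.

\begin{lemma}\label{lem:diff}
Let $A\le E$, and let $w$ list all functionals on $E$ that do not vanish on $A$.
\begin{enumerate}
\item If $S\le E$ and $S\not\supseteq A$, then $D_w$ vanishes on $\im M(S)$.
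\item If $T\neq\emptyset$, then $\varphi_T(E)\not\supseteq A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some functional vanishes on $S$ but not on $A$; say it is $\lambda_i$. For $i\notin T$, the maps $\varphi_T$ and $\varphi_{T\cup\{i\}}$ agree on $S$, so the terms of \eqref{eq:D} cancel in pairs. For the second item, take $i\in T$ and $a\in A$ with $\lambda_i(a)\ne0$. If $\varphi_T(y)=(a,0)$, then $y=a$ and $\lambda_i(y)=0$, which is impossible.
\end{proof}

\begin{proposition}[Exactness of links]\label{prop:exact}
Let $0\to N\to M\to M'\to0$ be an exact sequence of finitely generated modules, and fix $A$. Then
\[
0\to(\lk_AN)(U)\to(\lk_AM)(U)\to(\lk_AM')(U)\to0
\]
is exact whenever $\dim U$ is large enough.
\end{proposition}

\begin{proof}
By right exactness, we need only show that the kernel of $\lk_AN\to\lk_AM$ is negligible. It is finitely generated by Lemma \ref{lem:free} and Theorem \ref{thm:noeth}, so it suffices to show that its elements are torsion.

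Let $E=A\oplus U$, and let $x\in N(E)$ represent an element of the kernel. Then $x\in\sum_{S\not\supseteq A}\im M(S)$. With $w$ as in Lemma \ref{lem:diff}, we get $D_wx=0$ in $M(E\oplus\F^t)$, and hence in its subspace $N(E\oplus\F^t)$. Thus
\[
(\varphi_\emptyset)_*x=-\sum_{T\ne\emptyset}(-1)^{|T|}(\varphi_T)_*x .
\]
Each term on the right lies in $\im N(\varphi_T(E))$, and $\varphi_T(E)\not\supseteq A$. So the class of $x$ becomes zero in $(\lk_AN)(U\oplus\F^t)$.
\end{proof}

\begin{definition}\label{def:adm}
A chain complex $L=(\cdots\xrightarrow{\partial}L_1\xrightarrow{\partial}L_0\to0)$ of free modules is \emph{$k$-admissible} if $H_i(L)$ is negligible for every $i\ge1$ and $H_0(L)$ is generated in degree at most $k$.
\end{definition}

\begin{corollary}\label{cor:link}
If $L$ is $k$-admissible and $\dim A=j$, then $\lk_AL$ is $(k-j)$-admissible.
\end{corollary}

\begin{proof}
The terms of $\lk_AL$ are free by Lemma \ref{lem:free}. Right exactness gives $H_0(\lk_AL)=\lk_AH_0(L)$, which is generated in degree at most $k-j$. The modules $Z_i$ of cycles and $B_i$ of boundaries of $L$ are finitely generated. Apply Proposition \ref{prop:exact} to the sequences
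\[
0\to Z_i\to L_i\to B_{i-1}\to0
\qquad\text{and}\qquad
0\to B_i\to Z_i\to H_i(L)\to0 .
\]
For each $i\geq1$, this shows that $H_i(\lk_AL)$ and $\lk_AH_i(L)$ agree on all large spaces. The latter is negligible.
\end{proof}

\section{Testing Subspace-Hereditary Codes}\label{sec:testing}

Let $L$ be a complex of free modules, and write $L_i=\bigoplus_aR_{d_a}$. An \emph{$i$-cell} of $V$ is a basis element $x=(a,\varphi)$ of $L_i(V)$, where $\varphi:\F^{d_a}\to V$ is an injection. Its \emph{span} $\langle x\rangle$ is the image of $\varphi$, and $\dim x=d_a$. The boundary map has the form
\[
\partial(a,\varphi)=\sum_{(b,\iota)}c_{a,b,\iota}\,(b,\varphi\iota),
\]
where the coefficients and the finitely many injections $\iota$ do not depend on $V$ or $\varphi$. We call the cells $(b,\varphi\iota)$ the \emph{faces} of $x$. Their spans lie in $\langle x\rangle$.

Let $C^i(V)$ be the dual of $L_i(V)$, that is, the space of $\K$-valued functions on $i$-cells. Let $\delta f=f\circ\partial$. As usual, $f$ is a \emph{cocycle} if $\delta f=0$. Define
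\[
\|f\|=\sum_{x:\ f(x)\ne0}|V|^{-\dim x}
=\sum_a\Pr_\varphi\bigl[\varphi\text{ is injective and }f(a,\varphi)\ne0\bigr],
\]
where $\varphi$ is a uniformly random linear map $\F^{d_a}\to V$. This satisfies the triangle inequality, and is at most the number of summands of $L_i$.

We say that $L$ \emph{expands in degree $i$} if there is a constant $K$ such that, for every $V$ and every $f\in C^i(V)$, some cocycle $g\in C^i(V)$ satisfies $\|f-g\|\le K\|\delta f\|$. It is enough to check this when $\dim V$ is large. Indeed, in bounded dimension a nonzero $\delta f$ has norm bounded below, and we may take $g=0$.

\begin{theorem}\label{thm:expand}
For every $k$, every $k$-admissible complex expands in every degree $i\ge0$.
\end{theorem}

Let us first see that this gives the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L_0(V)$ have the basis $V^k\times[r]$. A tuple is a linear map $\F^k\to V$, and sorting tuples by their kernels shows that $L_0$ is free and generated in degree at most $k$. The space $C^0(V)$ consists of the functions $f:V^k\to\K^r$, and
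\[
\wt(f)\le\|f\|\le r\wt(f).
\]
Let $N(V)\le L_0(V)$ be the annihilator of $\calp(V)$. Since $\calp$ is subspace-hereditary, $N$ is a submodule. Using Theorem \ref{thm:noeth} repeatedly, choose a free module $L_1$ that maps onto $N$, a free module $L_2$ that maps onto the kernel of $L_1\to N$, and so on. The resulting complex is $k$-admissible, and its cocycles in degree $0$ are exactly the members of $\calp(V)$.

Let $s$ be the number of summands of $L_1$, and let $m$ be at least the dimension of every $1$-cell. For $d\le m$, a uniform injection $\varphi:\F^d\to V$ can be generated by choosing $W$ and then a uniform injection into $W$. If $\delta f(a,\varphi)\ne0$, then $f|_W\notin\calp(W)$. So by Theorem \ref{thm:expand} in degree $0$,
\[
\dist^*(f,\calp)\le K\|\delta f\|\le Ks\Pr\bigl[f|_W\notin\calp(W)\bigr].
\]
When $\dim V<m$, a tester can read all of $f$.
\end{proof}

In the rest of this section, constants may depend on the complex and on the degree, but never on $V$.

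\subsection{The acyclic case}

\begin{lemma}\label{lem:cone}
An admissible complex $L$ with $H_0(L)=0$ expands in every degree.
\end{lemma}

\begin{proof}
Fix $i$. Choose $s$ such that $H_t(L)(V)=0$ whenever $0\le t\le i$ and $\dim V\ge s$. Then the complex $L'(V)=L(V\oplus\F^s)$ is exact in degrees $0,\dots,i$ at every $V$. Let $\sigma:L\to L'$ be induced by the inclusions $V\to V\oplus\F^s$. There are homomorphisms $h_t:L_t\to L'_{t+1}$, for $0\le t\le i$, such that
\begin{equation}\label{eq:homotopy}
\partial h_t+h_{t-1}\partial=\sigma,\qquad h_{-1}=0 .
\end{equation}
Indeed, by induction $\sigma-h_{t-1}\partial$ takes values in the cycles. These are boundaries, and $L_t$ is free, so the map lifts to $L'_{t+1}$.

Let $\rho:\F^s\to V$ be a uniformly random linear map. Call a $t$-cell $x=(a,\varphi)$ \emph{transversal} if $(\varphi,\rho):\F^{d_a}\oplus\F^s\to V$ is injective. In this case put
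\[
\Gamma x=(\varphi,\rho)_*h_t(a,\mathrm{id})\in L_{t+1}(V),
\]
and otherwise put $\Gamma x=0$. Faces of transversal cells are transversal, so \eqref{eq:homotopy} gives $\partial\Gamma x+\Gamma\partial x=x$ for transversal $x$. Note that $\Gamma x$ is a combination of cells $(b,(\varphi,\rho)\iota)$ for boundedly many fixed injections $\iota$. If $\varphi$ is a uniform linear map, then so is each $(\varphi,\rho)\iota$.

Let $f\in C^i(V)$. Subtracting a cocycle, we may assume that $f$ has the least norm in its coset modulo cocycles. Define $g(x)=f(\Gamma\partial x)$. This is a coboundary, or zero if $i=0$, so it is a cocycle. For each summand $a$, we bound the probability over uniform $\varphi$ and $\rho$ that $x=(a,\varphi)$ is a cell with $f(x)\ne g(x)$.

If $x$ is transversal, then $f(x)-g(x)=(\delta f)(\Gamma x)$. By the union bound this case has probability $O(\|\delta f\|)$.

If $x$ is not transversal and $f(x)\neq g(x)$, then one of two things happens. Either $f(x)\ne0$, or $x$ has a transversal face $x'=(b,\varphi\iota)$ with $f(\Gamma x')\ne0$. Consider one of these boundedly many events on its own. It has probability $O(\|f\|)$. It is determined by the restriction of $(\varphi,\rho)$ to a fixed subspace, namely by $\varphi$ or by $(\varphi\iota,\rho)$, and it requires that restriction to be injective. Conditioned on such a restriction, $(\varphi,\rho)$ fails to be injective with probability at most $q^{d_a+s}/|V|$. So this case has probability $O(\|f\|/|V|)$.

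Hence for some $\rho$ and some constant $K$,
\[
\|f\|\le\|f-g\|\le K\|\delta f\|+K\|f\|/|V| .
\]
If $|V|\ge2K$, this gives $\|f\|\le2K\|\delta f\|$.
\end{proof}

\subsection{Localizing a cocycle}

Let $A\le V$ have dimension $j$. Write $C^i_A$ for the cochains supported on cells whose span contains $A$. For $z\in C^i(V)$, let $z|_A\in C^i_A$ agree with $z$ on those cells, and put
\[
\|z\|_A=|V|^j\,\bigl\|z|_A\bigr\| .
\]
In particular $\|z\|_0=\|z\|$.

The spaces $C^i_A$ form a subcomplex. If $V=A\oplus U$, this subcomplex is the cochain complex of $\lk_AL$ at $U$. By Lemma \ref{lem:free}, a cell of dimension $d$ becomes a cell of dimension $d-j$ in the link. Its weight there is
\[
|U|^{-(d-j)}=q^{j(d-j)}\cdot|V|^j|V|^{-d}.
\]
So on $C^i_A$ the norm of the link agrees with $\|\cdot\|_A$ up to a constant factor. In particular $\|\cdot\|_A$ is bounded by a constant.

The restriction of a cocycle to a link need not be a cocycle. The error is controlled by the smaller subspaces.

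\begin{lemma}\label{lem:leak}
There is a constant $K_1$ such that every cocycle $z\in C^i(V)$ and every nonzero $A\le V$ satisfy
\[
\|\delta(z|_A)\|_A\le K_1\max_{A'\subsetneq A}\|z\|_{A'} .
\]
\end{lemma}

\begin{proof}
We may assume that $j=\dim A$ is bounded, since otherwise no $i$-cell contains $A$ in its span. We have $\delta(z|_A)=-\delta(z-z|_A)$. So if $\delta(z|_A)$ is nonzero at a cell $x$, then $\langle x\rangle\supseteq A$, and $x$ has a face $y$ with $z(y)\ne0$ and $\langle y\rangle\not\supseteq A$.

Fix such a $y$. Let $A'=\langle y\rangle\cap A$, $j'=\dim A'$ and $d'=\dim y$. The span of $x$ contains $\langle y\rangle+A$, which has dimension $d'+j-j'$. Each subspace is the span of boundedly many $(i+1)$-cells. So there are $O(|V|^{d-d'-j+j'})$ possible cells $x$ of dimension $d$. Each contributes $|V|^{j-d}$ to the left-hand side, so together they contribute $O(|V|^{j'-d'})$. This is a constant times the contribution of $y$ to $\|z\|_{A'}$. Now sum over $y$ and over the boundedly many subspaces $A'$.
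\end{proof}

\begin{lemma}[Localization]\label{lem:local}
Suppose that $\lk_AL$ expands in degree $i$ for every $A\ne0$. Then there is $\eta>0$ with the following property. For every $V$ and every nonzero cocycle $z\in C^i(V)$, there are a subspace $A\le V$, possibly zero, and a cocycle $y\in C^i_A$ such that
\[
\|z\|_A\ge\eta\qquad\text{and}\qquad\bigl\|z|_A-y\bigr\|_A\le\tfrac12\|z\|_A .
\]
\end{lemma}

\begin{proof}
Let $D$ be the largest dimension of a summand of $L_i$. By the hypothesis and Lemma \ref{lem:leak}, there is a constant $K\ge1$ such that for $1\le\dim A\le D$, some cocycle $y\in C_A^i$ satisfies
\begin{equation}\label{eq:near}
\bigl\|z|_A-y\bigr\|_A\le K\max_{A'\subsetneq A}\|z\|_{A'} .
\end{equation}
Put $\eta_j=(2K)^{j-D}$ and $\eta=\eta_0$. Call a subspace $A$ of dimension $j\le D$ \emph{heavy} if $\|z\|_A\ge\eta_j$. If $z(x)\ne0$, then $\|z\|_{\langle x\rangle}\ge1$, so heavy subspaces exist. Let $A$ be one that is minimal under inclusion. If $A=0$, take $y=z$. Otherwise every proper subspace $A'$ of $A$ has $\|z\|_{A'}<\eta_{j-1}$, and the right-hand side of \eqref{eq:near} is at most $K\eta_{j-1}=\eta_j/2\le\|z\|_A/2$.
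\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expand}]
We use induction on $k$, for all degrees at once. The case $k<0$ is Lemma \ref{lem:cone}. Let $L$ be $k$-admissible with $k\ge0$, and fix $i\ge0$. By Corollary \ref{cor:link} and induction, the links of $L$ at nonzero subspaces expand in degree $i+1$. Let $\eta$ be given by Lemma \ref{lem:local} in that degree.

Only boundedly many values of $\dim A$ allow $C_A^{i+1}\ne0$. Each link, including $\lk_0L=L$, has negligible homology in degree $i+1\ge1$. So when $\dim V$ is large, for every $A\le V$, every cocycle in $C^{i+1}_A$ equals $\delta e$ for some $e\in C^i_A$. Also $\|e\|\le K_2|V|^{-\dim A}$ for a constant $K_2$, simply because $e\in C^i_A$.

Let $z\in C^{i+1}(V)$ be a nonzero cocycle. Take $A$ and $y=\delta e$ from Lemma \ref{lem:local}, and let $j=\dim A$. The cocycle $z-\delta e$ differs from $z$ only on cells whose span contains $A$. Hence
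\[
\|z\|-\|z-\delta e\|=|V|^{-j}\Bigl(\|z\|_A-\bigl\|z|_A-y\bigr\|_A\Bigr)\ \ge\ \frac{\eta}{2}|V|^{-j}.
\]
In particular,
\[
\|e\|\le\frac{2K_2}{\eta}\bigl(\|z\|-\|z-\delta e\|\bigr).
\]
Now let $f\in C^i(V)$, and apply this step repeatedly, starting from $z=\delta f$. The norm takes finitely many values and decreases at each step, so we reach $0$. The sum $e^*$ of the corrections satisfies $\delta e^*=\delta f$. By telescoping, $\|e^*\|\le(2K_2/\eta)\|\delta f\|$. Thus $g=f-e^*$ is the required cocycle.
\end{proof}

\section{Characterization and Structure of Testable Codes}\label{sec:charac}

\subsection{Proof of Theorem \ref{thm:charac}}

Suppose that $C$ is $t$-locally characterized, and put $m_0=kt$. If $\dim V<m_0$, the test reads the whole input. Otherwise, identify $\F^{m_0}$ with a subspace of $V$. Let $N_0$ be the set of linear equations that hold on $C$ and involve only tuples from this subspace. For every space $V'$, let $\calp(V')$ consist of the functions whose pullback along every injection $\F^{m_0}\to V'$ satisfies $N_0$. This is a subspace-hereditary code. Any $t$ tuples lie in a subspace of dimension $m_0$, and $C$ is invariant, so $\calp(V)=C$.

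The test picks a uniform $m_0$-dimensional subspace $W_0$, reads $f$ at its $q^{km_0}$ tuples, and checks that $f|_{W_0}\in\calp(W_0)$. Let $m\ge m_0$ and $c$ be given by Theorem \ref{thm:main} for $\calp$, with $c\le1$. We can generate $W_0$ by first choosing a uniform subspace $W$ of dimension $\min(m,\dim V)$. If $f|_W\notin\calp(W)$, then at least one of the at most $q^{mm_0}$ choices of $W_0\le W$ leads to rejection. So the soundness is at least $cq^{-mm_0}$. Since $\K$ is finite, there are only finitely many possible sets $N_0$, and we take the smallest of the resulting constants.

Conversely, suppose that $C$ has a local test with $t$ queries and positive soundness, and let $f\notin C$. Some run of the test rejects $f$ after querying a set $T$ of at most $t$ tuples. No codeword agrees with $f$ on $T$, because codewords are never rejected. So some linear equation supported on $T$ holds on $C$ and fails for $f$. \qed

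\subsection{Proof of Theorem \ref{thm:structure}}

Define the \emph{level} of a finitely generated module $M$ to be the largest $j$ for which $\lk_{\F^j}M$ is not negligible, and $-1$ if $M$ is negligible. It is finite by Lemma \ref{lem:free}. If $A\le B$, then $M_B(V)$ is a quotient of $M_A(V)$. So $M$ has level at most $\ell$ if and only if $\lk_{\F^{\ell+1}}M$ is negligible. In that case $M_B(V)=0$ for all $B$ of dimension greater than $\ell$, once $\dim V$ is large.

For a code $\calp$, take $M=L_0/N$ as in the proof of Theorem \ref{thm:main}. The dual of $M(V)$ is $\calp(V)$. The dual of $M_A(V)$ is the space of codewords supported on tuples whose span contains $A$. So $M$ and $\calp$ have the same level.

\begin{lemma}\label{lem:zero}
If $X$ is finitely generated and has level at most $0$, then $\dim X(\F^n)$ is a polynomial in $n$ for large $n$.
\end{lemma}

\begin{proof}
The torsion submodule is negligible, so we may factor it out and assume that all maps $\varphi_*$ of $X$ are injective. Fix one of finitely many generators, $x\in X(G)$ with $G=\F^d$. Say that a word $w$ with letters in the dual space $G^*$ \emph{kills} $x$ if $D_wx=0$, with $D_w$ as in \eqref{eq:D}. This does not depend on the order of the letters. We need three facts.
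\begin{enumerate}
\item[(a)] If $w$ kills $x$, then so does every longer word containing $w$.
\item[(b)] For every $w$, the set of $\nu\in G^*$ for which $(w,\nu)$ kills $x$ is a subspace.
\item[(c)] For every nonzero $v\in G$, some word all of whose letters are nonzero on $v$ kills $x$.
\end{enumerate}
For (a) and (b), let $w$ have length $t$, and let $x'$ be the image of $D_wx$ in $X(G\oplus\F^t\oplus\F)$. Then $D_{(w,\nu)}x=x'-(\tau_\nu)_*x'$, where $\tau_\nu(y,z,c)=(y,z,c+\nu(y))$. This gives (a). The set of $\nu$ for which $\tau_\nu$ fixes $x'$ is closed under addition. It is closed under nonzero scalars as well, because rescaling the last coordinate fixes $x'$ and conjugates $\tau_\nu$ to the corresponding multiple. This gives (b).

For (c), choose $E\supseteq G$ so large that $X_{\langle v\rangle}(E)=0$. By Lemma \ref{lem:diff}, the list of all functionals on $E$ that are nonzero on $v$ kills the image of $x$ in $X(E)$. Restrict these functionals to $G$, and use the injectivity of the maps of $X$.

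We claim that every letter has a power that kills $x$. Suppose not, and choose a maximal nonempty set $S\subseteq G^*$ such that no word over $S$ kills $x$. Its complement $\Lambda$ is the set of $\mu$ for which $(w,\mu^t)$ kills $x$ for some $t$ and some word $w$ over $S$. Clearly $0\in\Lambda$. Let $\lambda,\mu\in\Lambda$, and let $\nu$ be a linear combination of them. By (a), a common $w$ and $t$ serve for both, and $(w,\lambda^a,\mu^b)$ kills $x$ whenever $a+b=2t$. By (b) and induction on $c$, the word $(w,\lambda^a,\mu^b,\nu^c)$ kills $x$ whenever $a+b+c=2t$. So $\nu\in\Lambda$.

Thus $\Lambda$ is a proper subspace of $G^*$, and all its members vanish on some $v\ne0$. Every letter that is nonzero on $v$ then lies in $S$, contrary to (c). This proves the claim. By (a), there is an $s$ such that every word of length $s$ kills $x$. We choose one $s$ for all the generators.

For a finitely generated module $Y$, let $(\Delta Y)(U)$ be the cokernel of $Y(U)\to Y(\F\oplus U)$. The module $U\mapsto R_d(\F\oplus U)$ is free, as one sees by sorting injections as in Lemma \ref{lem:free}. So $\Delta Y$ is finitely generated. The kernel of $Y(U)\to Y(\F\oplus U)$ is torsion, hence negligible. Therefore
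\[
\dim(\Delta Y)(\F^n)=\dim Y(\F^{n+1})-\dim Y(\F^n)
\]
for large $n$. It remains to show that $\Delta^sX$ is torsion, since it is then negligible. Explicitly,
\[
(\Delta^sX)(U)=X(\F^s\oplus U)\Big/\sum_{i=1}^s\im X(H_i\oplus U),
\]
where $H_1,\dots,H_s$ are the coordinate hyperplanes of $\F^s$. This space is spanned by the classes of the elements $\varphi_*x$, where $x\in X(G)$ is a generator and $\varphi=(\alpha,\beta):G\to\F^s\oplus U$ is an injection. We show that these are torsion by induction on $\dim\ker\beta$.

Suppose that $\beta$ is injective, and let $w$ list the $s$ coordinates of $\alpha$. Push the identity $D_wx=0$ forward along the injection $(y,z)\mapsto(z,\beta y)$. The term $T=[s]$ becomes $\pm\varphi_*x$, and every other term lies in some $\im X(H_i\oplus U)$. So the class of $\varphi_*x$ is zero.

Otherwise, choose $\lambda\in G^*$ that does not vanish on $\ker\beta$. Push the identity $D_{\lambda^s}x=0$ forward along $\varphi\oplus\mathrm{id}$. This writes the image of $\varphi_*x$ under $U\to U\oplus\F^s$ as a combination of elements $\varphi'_*x$. The component of each $\varphi'$ in $U\oplus\F^s$ has the smaller kernel $\ker\beta\cap\ker\lambda$. By induction these elements are torsion in $\Delta^sX$, and hence so is $\varphi_*x$.
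\end{proof}

The next proposition reduces every module to the case of level $0$. Its construction is one of the Grassmannian functors of Djament \cite{Djament}, who conjectured a description of this kind for functors defined on all linear maps.

\begin{proposition}\label{prop:omega}
Let $M$ be finitely generated of level $\ell\ge0$, and put
\[
\Omega(V)=\bigoplus_{A\le V,\ \dim A=\ell}M_A(V).
\]
Then $X=\lk_{\F^\ell}M$ has level $0$, and $\Omega$ is a finitely generated module. The sum $\pi:M\to\Omega$ of the quotient maps is a homomorphism whose kernel and cokernel have level less than $\ell$.
\end{proposition}

\begin{proof}
A subspace fails to contain $A+B$ if and only if it fails to contain $A$ or fails to contain $B$. Therefore
\begin{equation}\label{eq:iterate}
M_A(V)\Big/\sum_{S\supseteq A,\ S\not\supseteq B}\im M(S)\ =\ M_{A+B}(V).
\end{equation}
Take $A=\F^\ell$ and let $B$ be a line in $U$. The subspaces of $A\oplus U$ that contain $A$ are those of the form $A\oplus S'$, so \eqref{eq:iterate} says that $X_B(U)=M_{A+B}(A\oplus U)$. This vanishes for large $U$. As $X$ is not negligible, it has level $0$.

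An injection $\varphi:V\to V'$ acts on $\Omega$ by sending the summand of $A$ to the summand of $\varphi(A)$. Every pair $A\le V$ is isomorphic to a pair $\F^\ell\le\F^\ell\oplus U$, so generators of $X$ generate $\Omega$. If $A'\not\subseteq\varphi(V)$, then $\varphi_*M(V)$ maps to zero in $M_{A'}(V')$. Hence $\pi$ is a homomorphism.

Now let $\dim B=\ell$. By \eqref{eq:iterate}, $\Omega_B(V)=\bigoplus_AM_{A+B}(V)$. For large $V$ all summands with $A\ne B$ vanish, because $\dim(A+B)>\ell$. So $\pi$ induces an isomorphism $M_B(V)\to\Omega_B(V)$. By Proposition \ref{prop:exact}, the links at $B$ of the kernel and of the cokernel of $\pi$ are negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We prove the dimension formula for all finitely generated modules, by induction on the level. At level $-1$ take $Q=0$. At level $\ell\geq0$, Proposition \ref{prop:omega} gives
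\[
\dim M(\F^n)=\binom{n}{\ell}_{\!q}\dim X(\F^{n-\ell})+\dim(\ker\pi)(\F^n)-\dim(\operatorname{coker}\pi)(\F^n).
\]
The Gaussian binomial coefficient is a polynomial of degree $\ell$ in $q^n$. By Lemma \ref{lem:zero}, the factor next to it is a nonzero polynomial in $n$ for large $n$. By induction, the last two terms are polynomials in $n$ and $q^n$ of degree less than $\ell$ in $q^n$.

For the minimum weight, let $V=\F^n$ with $n$ large. If $\dim A=\ell$, then $M_A(V)\ne0$. So there is a nonzero codeword in $C^0_A$, and its weight is $O(|V|^{-\ell})$.

Conversely, let $z$ be any nonzero codeword. By Theorem \ref{thm:expand} and Corollary \ref{cor:link}, we may apply Lemma \ref{lem:local} in degree $0$ to the resolution of $M$. The cocycle $y\in C^0_A$ that it gives is nonzero, since $\|z|_A-y\|_A<\|z\|_A$. So $M_A(V)\ne0$, and hence $\dim A\le\ell$. It follows that
\[
r\wt(z)\ge\|z\|\ge|V|^{-\dim A}\|z\|_A\ge\eta|V|^{-\ell}. \qedhere
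\]
\end{proof}

\section{Concluding Remarks and Open Problems}\label{sec:conclusion}

The main problem left open is to remove the assumption of linearity.

\begin{conjecture}\label{conj}
For every $k$, every subspace-hereditary property of functions $V^k\to\{0,1\}$ is testable with one-sided error.
\end{conjecture}

Our argument cannot prove this as it stands. It yields a rejection probability linear in the distance, and that fails already for triangle-freeness in arity one \cite{FL}. Proposition \ref{prop:omega} does suggest what the structured objects in a regularity lemma of arity $k$ should be: polynomials in the links of subspaces of dimension less than $k$.

We close with two further questions.

\begin{itemize}
\item How does the soundness in Theorem \ref{thm:charac} depend on $t$? We use Theorem \ref{thm:noeth} to bound the dimensions of the cells and the point at which links become exact. Effective versions of these bounds would make the constant explicit.

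\item For affine-invariant codes of arity one that are defined by the orbit of a single constraint, the soundness in \cite{KS} does not depend on $q$. Ours does, starting with the length of the word in Lemma \ref{lem:diff}. Which codes of higher arity have local tests whose parameters are independent of the field?
\end{itemize}

\end{document}
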